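\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{corl}[prop]{Corollary}

\def\tm#1{\item[{\rm (#1)}]}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\cP}{\mathcal{P}}

\title{On orders of groups with difference sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Paley's construction gives a nontrivial difference set in the group of order $p$ for every prime $p\geq 7$ with $p\equiv 3\bmod 4$. We prove that these primes account for almost all orders of finite groups, abelian or not, that contain a nontrivial difference set: the number of such orders up to $x$ is asymptotic to $x/(2\log x)$. In particular, this establishes the asymptotic form of the Song--Golomb conjecture on cyclic Hadamard difference sets. Along the way, we show that for almost all $v\not\equiv 3\bmod 4$ there is no nontrivial symmetric design on $v$ points.
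\end{abstract}

\maketitle

\section{Introduction}

A \emph{$(v,k,\lambda)$-difference set} is a $k$-subset $D$ of a group of order $v$ such that the quotients $d_1d_2^{-1}$, $d_1,d_2\in D$, cover each nonidentity element exactly $\lambda$ times. The translates of $D$ are the blocks of a \emph{symmetric $(v,k,\lambda)$-design}, i.e. a system of $v$ blocks of size $k$ on $v$ points in which any two points lie in exactly $\lambda$ blocks. The difference set and the design are \emph{nontrivial} if $2\leq k\leq v-2$. The theory goes back to Paley~\cite{Paley} and Singer~\cite{Singer}, and in the nonabelian case to Bruck~\cite{Bruck}. Our general reference is~\cite{BJL}.

A basic problem of this theory is to determine the orders $v$ for which a nontrivial difference set exists. Every prime $v\geq 7$ with $v\equiv 3\bmod 4$ is such an order, because the nonzero squares modulo $v$ form a difference set~\cite{Paley}. The remaining orders in the known infinite families of abelian difference sets are much sparser (see~\cite{Kol} for a current list). On the other hand, the equation $k(k-1)=\lambda(v-1)$ has a nontrivial solution whenever $v-1$ is not a prime power, so counting alone excludes almost nothing.

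The best known case of the problem concerns cyclic difference sets with the \emph{Hadamard parameters} $(4n-1,2n-1,n-1)$ or, equivalently, binary sequences with ideal autocorrelation. Song and Golomb~\cite{SG} conjectured that in this case $v$ is a prime, a product of twin primes, or one less than a power of~$2$. The evidence for the conjecture is mainly computational. Baumert and Gordon~\cite{BG} left seven undecided values below $10^4$, and three of them were recently eliminated by Zhang and Huang~\cite{ZH}. The conjecture predicts that the number of admissible $v\leq x$ is asymptotic to $x/(2\log x)$. For the prime power conjecture on cyclic difference sets with $\lambda=1$, the analogous prediction was proved by Peluse~\cite{Pel}. A result of another type, in which $v$ is special and $k$ and $\lambda$ are arbitrary, is due to Ryabov~\cite[Theorem~1.4]{Ry}: the group of prime order $p$ has no nontrivial difference set if $p$ is a Fermat prime or $p=4q+1$ for a prime $q>3$.

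In the present paper, we solve the problem asymptotically with no restriction on the parameters or on the group. Let $\mathcal{D}$ be the set of orders of all finite groups containing a nontrivial difference set.

\begin{theo}\label{main1}
The number of integers $v\leq x$ in $\mathcal{D}$ that are not primes congruent to $3$ modulo $4$ is
$$O\left(\frac{x}{\log x}\exp\left(-\tfrac{1}{7}\sqrt{\log\log x}\right)\right).$$
In particular, $|\mathcal{D}\cap[1,x]|\sim x/(2\log x)$.
\end{theo}

We are not aware of an earlier proof even of the fact that $\mathcal{D}$ has density zero. Since Paley difference sets of prime order are cyclic and have the Hadamard parameters, we obtain the asymptotic form of the Song--Golomb conjecture.

\begin{corl}\label{golomb}
The number of $v\leq x$ for which there is a cyclic difference set with the Hadamard parameters is asymptotic to $x/(2\log x)$. The number of counterexamples $v\leq x$ to the Song--Golomb conjecture is $o(x/\log x)$.
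\end{corl}

We do not prove the conjecture for every individual $v$; in that form it remains open. One part of our argument needs no group, and it gives the following theorem.

\begin{theo}\label{main2}
All but $O(x/(\log x)^{1/20})$ integers $v\leq x$ have the following property: if a nontrivial symmetric $(v,k,\lambda)$-design exists, then $v\equiv 3\bmod 4$ and one of the numbers $(k-1)(v-k)$ and $k(v-k-1)$ is a square.
\end{theo}

Thus, the numbers of points of nontrivial symmetric designs form a set of upper density at most $1/4$. The Hadamard conjecture implies that the density is exactly $1/4$.

Our argument resembles in outline that of~\cite[Section~3]{Ry}. There, one first finds all possible parameters by distributing the factors of $v-1$ between $k$ and $k-1$, and then examines the multiplicative orders modulo $v$ of the prime divisors of $k-\lambda$, separating the self-conjugate primes from the others. In~\cite{Ry}, the special shape of $v-1$ leaves at most two parameter sets up to complementation. We carry out two similar steps for all $v\leq x$ at once. The first step gives about $x\log x$ parameter sets, which correspond to points of modular hyperbolas, and the second step becomes a sieve on these points. The idea of combining Mann's self-conjugacy test with an upper bound sieve, after fixing a few prime divisors, is taken from~\cite{Pel}. That paper deals with a one-parameter family and has to save just over one logarithm, whereas we have to save more than two. When $v$ has few prime divisors, the sieve alone is not enough, and we add the device that Erd\H{o}s~\cite{Erd} used for the multiplication table problem.

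The paper is organized as follows. In Section~2, we parametrize symmetric designs and give two necessary conditions for existence. Section~3 collects estimates for sums over primes, and Section~4 contains the sieve. Theorems~\ref{main2} and~\ref{main1} are proved in Sections~5 and~6, respectively. Section~7 discusses the limits of the method. Throughout the paper, $\ell$, $p$, and $r$ denote primes, $\varphi$ is the Euler function, $\tau$ is the divisor function, and all implied constants are absolute.

\section{Symmetric designs and difference sets}

All designs and difference sets below are nontrivial, and all designs are symmetric. Put $n=k-\lambda$. The equation $k(k-1)=\lambda(v-1)$ can be rewritten in each of the forms
\begin{equation}\label{basic}
n(v-1)=k(v-k),\qquad k^2=n+\lambda v,\qquad \lambda(v-2n-\lambda)=n(n-1).
\end{equation}
In particular, $\lambda\geq 1$ and $2\leq n<v$. Complementation replaces $k$ by $v-k$ and preserves $v$ and $n$.

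By a \emph{triple} we mean a triple $(m,b,f)$ of positive integers such that $b<m\leq f$ and $bf\equiv 1\bmod m$. With a triple we always associate the positive integers
$$c=m-b,\qquad a=\frac{cf+1}{m},\qquad v=mf+1,\qquad n=ab,\qquad g=\gcd(a,b).$$
They satisfy
\begin{equation}\label{ident}
am-cf=1,\qquad am+bf=v,\qquad am^2=b+cv.
\end{equation}
It follows that $\gcd(m,bfv)=\gcd(c,ab)=1$, that $g$ divides $v$, and that every common prime divisor of $n$ and $v$ divides~$g$.

\begin{lemm}\label{param}
Given a $(v,k,\lambda)$-design, there is a triple with the same $v$ and $n$ such that, up to complementation, $k-1=cf$ and $v-k=bf$.
\end{lemm}

\begin{proof}
By Eq.~\eqref{basic}, $v-1$ divides $k(v-k)$. No prime divisor of $v-1$ divides both $k$ and $v-k$. Hence $v-1=mf$, where $m=\gcd(k,v-1)$ and $f=\gcd(v-k,v-1)$. Passing to the complement if necessary, we may assume that $m\leq f$. Write $k=am$ and $v-k=bf$. Then $am+bf=mf+1$. So $bf\equiv 1\bmod m$ and $k-1=(m-b)f$, which gives $b<m$. Finally, $k-\lambda=k(v-k)/(v-1)=ab$.
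\end{proof}

We call it \emph{the triple of the design}. For odd $v$, put $\varepsilon=(-1)^{(v-1)/2}$.

\begin{lemm}\label{brc}
Suppose that a $(v,k,\lambda)$-design exists.
\begin{enumerate}
\tm{1} If $v$ is even, then $n$ is a square.
\tm{2} If $v$ is odd and an odd prime $r\nmid v$ divides $n$ to an odd power, then $\leg{\varepsilon v}{r}=1$.
\end{enumerate}
\end{lemm}

\begin{proof}
The Bruck--Ryser--Chowla theorem (see~\cite{CR} or~\cite[Chapter~II]{BJL}) consists of Statement~(1) and of the assertion that for odd $v$ the equation $x_1^2=nx_2^2+\varepsilon\lambda x_3^2$ has a nonzero integer solution. So the Hilbert symbol $(n,\varepsilon\lambda)_r$ equals~$1$. Also $(n,\lambda v)_r=1$ because $k^2=n+\lambda v$. Therefore $(n,\varepsilon v)_r=1$, which is Statement~(2).
\end{proof}

For abelian groups, the next lemma is a form of Mann's test~\cite{Mann}. Conditions of this kind for automorphisms of arbitrary designs go back to Hughes~\cite{Hughes} and Lander~\cite{Lander}. We include a proof, since it is important for us that no homomorphic image of the group is needed.

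\begin{lemm}\label{mann}
Let $G$ be a group of odd order $v$ with a difference set $D$. Suppose that $p$ divides $v$ and $r\neq p$ divides $n$ to an odd power. Then $r$ has odd order modulo~$p$. In particular, $\leg{r}{p}=1$.
\end{lemm}

\begin{proof}
Let $A$ be the $G\times G$ matrix whose $(h,h')$-entry is $1$ if $h(h')^{-1}\in D$ and $0$ otherwise. Then $AA^T=nI+\lambda J$, where $J$ is the all-one matrix. Choose $u\in G$ of order $p$ and a primitive $p$th root of unity $\zeta$. Let $V$ be the space of all functions $\psi:G\to\mathbb{C}$ such that $\psi(hu)=\zeta\psi(h)$ for all $h\in G$. Both $A$ and $A^T$ commute with right translations, so they preserve $V$, while $J$ vanishes on $V$.

The space $V$ has an orthonormal basis indexed by the cosets $h\langle u\rangle$, whose member takes the value $\zeta^i/\sqrt{p}$ at $hu^i$ and is zero outside the coset. In this basis, the restriction of $A$ has a matrix $B$ over $\mathbb{Z}[\zeta]$ with $BB^*=nI$. Thus,
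$$\delta\overline{\delta}=n^{v/p},\qquad\text{where }\delta=\det B\in\mathbb{Z}[\zeta].$$
If $r$ has even order modulo $p$, then $-1$ is a power of $r$ modulo $p$, i.e. $r$ is self-conjugate. In this case, complex conjugation fixes every prime ideal over $r$, and so $\delta\overline{\delta}$ has even valuation at such an ideal. However, the valuation of $n^{v/p}$ is odd, because $r$ is unramified and $v/p$ is odd, a contradiction.
\end{proof}

\section{Sums over primes}

From now on, $x$ is sufficiently large and
$$L=\log x,\qquad w=L^{20},\qquad z=\exp\left(L/(\log L)^2\right).$$
Let $\cP$ be the set of primes in $(w,z]$, and let $\nu(N)$ be the number of primes from $\cP$ dividing~$N$. We write $A\lessapprox B$ if $A\ll(\log L)^CB$ for an absolute constant $C$. By the Mertens theorem,
$$\Lambda=\sum_{\ell\in\cP}\frac1\ell=\log L-3\log\log L+O(1).$$
So $\Lambda\leq\log L$, and $\exp(-\kappa\Lambda)\lessapprox L^{-\kappa}$ for $0\leq\kappa\leq 3$. The primes from $\cP$ dividing a given positive integer $N\leq x^{10}$ contribute $O(1)$ to $\Lambda$. Hence they can be added to or removed from sums of this kind, and we do so without comment.

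Given $\psi:\cP\to[0,1]$, let $\psi(N)$ be the product of $\psi(\ell)$ over all $\ell\in\cP$ dividing $N$. The reciprocals of the primes up to $x$ outside $\cP$ sum to $O(\log\log L)$. So comparison with the Euler product gives
\begin{equation}\label{euler}
\sum_{N\leq y}\frac{\psi(N)}{N}\lessapprox\exp\Big(\sum_{\ell\in\cP,\ \ell\leq y}\frac{\psi(\ell)}{\ell}\Big),\qquad 2\leq y\leq x.
\end{equation}
By~\cite[Theorem~01]{HT}, we have $\sum_{N\leq y}\psi(N)\ll(y/\log y)\sum_{N\leq y}\psi(N)/N$. In particular,
\begin{equation}\label{mean}
\sum_{N\leq y}\eta^{\nu(N)}\lessapprox y(\log y)^{\eta-1},\qquad 0<\eta\leq 1,\quad 2\leq y\leq x.
\end{equation}

We only need upper bounds for sums over split primes, so exceptional zeros cause no difficulty. The following estimate is standard.

\begin{lemm}\label{split}
Let $K$ be a number field of degree $d$ and discriminant $\Delta$, and let $w\leq y\leq z$. Then the sum of $1/\ell$ over the primes $\ell\in(y,z]$ that split completely in $K$ is at most
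$$\frac1d\log\frac{\log z}{\log y}+O\left(1+\frac{\log|\Delta|}{d\log y}\right).$$
\end{lemm}

\begin{proof}
Let $1<s\leq 2$. In the partial fraction expansion of $-\zeta_K'/\zeta_K(s)$ given by the Hadamard factorization~\cite[Theorem~5.6]{IK}, each nontrivial zero makes a contribution with negative real part, and the gamma factors contribute $O(d)$. Hence
$$d\sum_{\ell\text{ split}}\frac{\log\ell}{\ell^s}\leq-\frac{\zeta_K'}{\zeta_K}(s)\leq\frac1{s-1}+\frac12\log|\Delta|+O(d).$$
Keep only the primes in $(y,z]$ and integrate from $1+1/\log z$ to $1+1/\log y$. A prime $\ell$ then contributes $d$ times
$$\ell^{-1-1/\log z}-\ell^{-1-1/\log y}\geq\frac1\ell-\frac{\log\ell}{\ell\log z}-\ell^{-1-1/\log y}.$$
Each of the last two terms sums to $O(1)$ over the primes in $(y,z]$.
\end{proof}

For an integer $M$, put $S(M)=\sum_{\ell\in\cP}\frac1\ell\leg{M}{\ell}$. A positive integer $N$ is called \emph{good} if $S(M)\leq C_0$ for every nonsquare $M\in\{N,-N\}$, and \emph{bad} otherwise. Here $C_0$ is the absolute constant from the next lemma.

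\begin{lemm}\label{bad}
There is $C_0$ such that for every $Q\geq 1$, the number of bad $N\leq Q$ is $O(Q/w)$. Consequently, the sum of $1/N$ over the bad $N\leq x$ is $O(L/w)$.
\end{lemm}

\begin{proof}
Put $y=\min\{z,\max\{w,Q^{1/4}\}\}$, and let $M$ be a nonsquare with $|M|\leq Q$. If $y<z$, then $\log(4|M|)\ll\log y$. So Lemma~\ref{split} for $\mathbb{Q}(\sqrt M)$ and the Mertens theorem show that the primes in $(y,z]$ contribute at most an absolute constant $C_1$ to $S(M)$. Put $C_0=C_1+1$. If $Q\leq w^4$, then $y=w$ and no $N\leq Q$ is bad. Otherwise, $y\leq Q^{1/4}$. For $\ell\neq\ell'$, the sum of $\leg{M}{\ell\ell'}$ over any interval is at most $\ell\ell'$ in absolute value. Therefore
$$\sum_{|M|\leq Q}\Big(\sum_{w<\ell\leq y}\frac1\ell\leg{M}{\ell}\Big)^2\ll Q\sum_{\ell>w}\frac1{\ell^2}+y^2\ll\frac Qw.$$
Every bad $N\leq Q$ gives a term greater than $1$ on the left. The last assertion follows by partial summation.
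\end{proof}

The last lemma of this section is a crude but uniform relative of Hasse's theorem~\cite{Hasse} on primes modulo which a given number has even order. Put
$$T=\exp\left(\tfrac12\sqrt{\log L}\right).$$

\begin{lemm}\label{even}
Let $\rho\in(0,1)$ be a rational number with denominator at most $T$, and let $\mathcal{E}(\rho)$ be the set of all $\ell\in\cP$ modulo which $\rho^2$ has even order. Then
$$\sum_{\ell\in\mathcal{E}(\rho)}\frac1\ell\geq\frac16\sqrt{\log L}-O(1).$$
\end{lemm}

\begin{proof}
Since $T<w$, the number $\rho$ is a unit modulo every $\ell\in\cP$. Write $\rho=\rho_0^{2^j}$, where $j\geq 0$ and $\rho_0$ is a positive rational nonsquare, and put $q=2^{j+3}$. The denominator of $\rho$ is at least $2^{2^j}$, and hence $q\leq 6\sqrt{\log L}\leq\log w$. By the Siegel--Walfisz theorem, the sum of $1/\ell$ over $\ell\in\cP$ with $\ell\equiv 1\bmod q$ is $2\Lambda/q+O(1)$.

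Let $K$ be the compositum of the $q$th cyclotomic field and the real quartic field $\mathbb{Q}(\rho_0^{1/4})$. The latter is not normal, so it lies in no abelian field. Hence $[K:\mathbb{Q}]\geq 2\varphi(q)=q$. The root discriminant of $K$ is at most the product of those of the two fields, and so at most $4qT^3\leq w$. By Lemma~\ref{split}, the sum of $1/\ell$ over $\ell\in\cP$ that split completely in $K$ is at most $\Lambda/q+O(1)$.

Suppose that $\ell\in\cP$ is congruent to $1$ modulo $q$ and does not split completely in $K$. Then $\rho_0$ is not a fourth power modulo $\ell$, and so its order is divisible by $q/2=2^{j+2}$. Hence $\rho^2=\rho_0^{2^{j+1}}$ has even order. Thus, the required sum is at least $\Lambda/q-O(1)$.
\end{proof}

\section{A sieve for triples}

We use Brun's pure sieve (see~\cite[Chapter~6]{FI}) in the following weighted form.

\begin{lemm}\label{brun}
Let $j\in\{1,2\}$, let $\mathcal{F}\subseteq\mathbb{Z}^j$ be finite, and let $\cP'\subseteq\cP$ and $X,R>0$. Suppose that for every squarefree $q\geq 1$ composed of primes from $\cP'$, each class of $\mathbb{Z}^j$ modulo $q$ contains $X/q^j+O(R)$ elements of $\mathcal{F}$. For $\ell\in\cP'$, let $W_\ell:\mathbb{F}_\ell^j\to[0,1]$ be a function with mean value $\mu_\ell$. Then
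$$\sum_{\alpha\in\mathcal{F}}\prod_{\ell\in\cP'}W_\ell(\alpha)\ll X\Big(\prod_{\ell\in\cP'}\mu_\ell+L^{-10}\Big)+Rx^{1/1000}.$$
\end{lemm}

\begin{proof}
Put $u_\ell=1-\mu_\ell$ and $U=\sum u_\ell$. If $U>10\log L$, replace some of the $W_\ell$ by $1$ so that $10\log L-1<U\leq 10\log L$. The left-hand side does not decrease, and the new product of the means is $O(L^{-10})$. So we may assume that $U\leq 10\log L$.

Let $H$ be the least even integer with $H\geq 100\log L$, and let $E_i$ be the $i$th elementary symmetric function. For any family $y=(y_\ell)$ of numbers in $[0,1]$, the Bonferroni inequalities give
$$\prod(1-y_\ell)\leq\sum_{i=0}^H(-1)^iE_i(y)\leq\prod(1-y_\ell)+E_H(y).$$
Apply the first inequality to $y_\ell=1-W_\ell(\alpha)$ and sum over $\alpha$. The term corresponding to a squarefree $q\leq z^H$ sums to $\pm X\prod_{\ell\mid q}u_\ell+O(Rq^2)$. By the second inequality for $y=u$, the total is at most
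$$X\Big(\prod\mu_\ell+E_H(u)\Big)+O(Rz^{3H}).$$
It remains to note that $E_H(u)\leq U^H/H!\leq(3/10)^H\leq L^{-10}$ and $z^{3H}\leq x^{1/1000}$.
\end{proof}

\begin{lemm}\label{hyperbola}
Let $2\leq m\leq\sqrt x$ and $\gcd(q,m)=1$. Then each class of $\mathbb{Z}^2$ modulo $q$ contains
$$\frac{\varphi(m)x}{m^2q^2}+O(xm^{-4/3})$$
pairs $(b,f)$ such that $1\leq b\leq m$, $1\leq f\leq x/m$, and $bf\equiv 1\bmod m$.
\end{lemm}

\begin{proof}
Write $b=b_0+qi_1$ and $f=f_0+qi_2$. First, let $i_1$ and $i_2$ run over intervals $I_1$ and $I_2$ of at most $m$ integers each. Expand the indicators of the intervals in additive characters modulo $m$. The coefficient of frequency $h$, $|h|\leq m/2$, is $O(1/(1+|h|))$. The zero frequencies give $|I_1||I_2|\varphi(m)/m^2$ solutions. Any other pair $(h_1,h_2)$ gives, up to a root of unity, a Kloosterman sum, which by the Weil bound~\cite[Corollary~11.12]{IK} is at most $\tau(m)\gcd(h_1,h_2,m)^{1/2}m^{1/2}$ in absolute value. So these pairs contribute $O(\tau(m)^2m^{1/2}\log^2m)=O(m^{2/3})$.

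In the situation of the lemma, $i_1$ takes $m/q+O(1)$ values, and $i_2$ takes $x/(mq)+O(1)$ values. Split the range of $i_2$ into $O(x/m^2)$ intervals of at most $m$ integers and add up the results.
\end{proof}

Further we consider only triples with $v\leq x$; then $m<\sqrt x$. A triple is called \emph{small} if $m\leq x^{1/10}$ and \emph{large} otherwise.

Fix $m$ and a positive integer $Q$. By \emph{weights} we mean functions $W_\ell:\mathbb{F}_\ell^2\to[0,1]$ of the pair $(b,f)$, given for all $\ell\in\cP$ with $\ell\nmid mQ$. All products below are over these $\ell$. Put
$$W=\prod_\ell W_\ell(b,f),\qquad\mu_\ell(b)=\frac1\ell\sum_{f\in\mathbb{F}_\ell}W_\ell(b,f),\qquad\mu_\ell=\frac1\ell\sum_{b\in\mathbb{F}_\ell}\mu_\ell(b).$$

\begin{prop}\label{sieve}
In the above notation, the following statements hold.
\begin{enumerate}
\tm{1} Let $m\leq x^{1/10}$ and $Q=Q_1Q_2\leq x^{2/3}$, where $\gcd(Q_1,Q_2)=1$. Then the sum of $W$ over the triples with given $m$ and $b$ such that $Q_1\mid v$ and $Q_2\mid a$ is
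$$\ll\frac{x}{m^2Q}\Big(\prod_\ell\mu_\ell(b)+L^{-10}\Big).$$
\tm{2} Let $m>x^{1/10}$, $Q\leq x^{1/100}$, and $h\mid Q$. Then the sum of $W$ over the triples with given $m$ such that $Q\mid v$ and $h\mid b$ is
$$\ll\frac{x}{mQh}\Big(\prod_\ell\mu_\ell+L^{-10}\Big).$$
\end{enumerate}
\end{prop}

\begin{proof}
For given $m$ and $b$, we have $f=f_0+mi$, $v=v_0+m^2i$, and $a=a_0+ci$ with $i\in\mathbb{Z}$. Since $\gcd(v,m)=\gcd(a,c)=1$, the two divisibility conditions in Statement~(1) hold for at most one class of $i$ modulo $Q$. So $f$ lies in a progression with difference $mQ$ inside $[1,x/m]$. Apply Lemma~\ref{brun} to it with $j=1$, $X=x/(m^2Q)\geq x^{2/15}$, and $R=1$.

In Statement~(2), the sum is empty unless $\gcd(Q,m)=1$. In that case, the pairs $(b,f)$ lie in $Q/h$ classes modulo $Q$. By Lemma~\ref{hyperbola}, we may apply Lemma~\ref{brun} to each class with $j=2$, $X=\varphi(m)x/(m^2Q^2)$, and $R=xm^{-4/3}$. The error term is admissible because
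$$Rx^{1/1000}\leq\frac xm\,x^{-1/30+1/1000}\ll\frac{x}{mQ^2}L^{-10}.\qedhere$$
\end{proof}

As $\ell\nmid m$, the numbers $a$, $c$, $n$, and $v$ are well-defined functions on $\mathbb{F}_\ell^2$. All means below are computed from one observation. If $\ell\nmid bc$ and $b$ is fixed, then the conditions $\ell\mid a$, $\ell\mid v$, and $\ell\mid f$ hold exactly for
\begin{equation}\label{three}
f=-1/c,\qquad f=-1/m,\qquad f=0
\end{equation}
in $\mathbb{F}_\ell$, respectively. These three residues are distinct, and $v=-b/c$ at the first of them.

\section{Proof of Theorem~\ref{main2}}

A triple is called \emph{regular} if $n$ is not a square, $n$ is not divisible by the square of any integer greater than $w$, and the number $bc$ and all divisors of $n$ and of $v$ are good.

\begin{lemm}\label{regular}
The number of $v\leq x$ for which there is a design on $v$ points with a nonregular triple is $O(xL^{-2})$.
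\end{lemm}

\begin{proof}
By Lemma~\ref{bad}, only $O(xL/w)$ integers up to $x$ have a bad divisor. This deals with the condition on $v$. It also shows that the set $\mathcal{N}$ of all $n\in[2,x]$ violating one of the conditions on $n$ has size $O(xL^{-19})$. By the last part of Eq.~\eqref{basic}, $v$ is determined by $n$ and the divisor $\lambda$ of $n(n-1)$. So the number of $v$ arising from $\mathcal{N}$ is at most
$$\sum_{n\in\mathcal{N}}\tau(n)\tau(n-1)\leq|\mathcal{N}|^{1/2}\Big(\sum_{n\leq x}\tau(n)^4\Big)^{1/2}\ll(xL^{-19})^{1/2}(xL^{15})^{1/2}=xL^{-2}.$$
Finally, $bc\leq x$, and there are at most $2x/m^2\leq x/(bc)$ triples with given $b$ and $c$. So the number of triples with bad $bc$ is at most
$$x\sum_{N\leq x,\ N\text{ bad}}\frac{\tau(N)}N\ll x\Big(\frac Lw\Big)^{1/2}\Big(\sum_{N\leq x}\frac{\tau(N)^2}N\Big)^{1/2}\ll xL^{-7}.\qedhere$$
\end{proof}

Suppose that the triple of a design is regular. Then $v$ is odd by Lemma~\ref{brc}(1), and $g\leq w$ because $g^2$ divides $n$. If $\ell\in\cP$ divides $n$, then $\ell^2\nmid n$, and $\ell\nmid v$ because $\ell\nmid g$. So Lemma~\ref{brc}(2) gives
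\begin{equation}\label{residue}
\leg{\varepsilon v}{\ell}=1\quad\text{for all }\ell\in\cP\text{ dividing }n.
\end{equation}

A triple is called \emph{special} if it is small, $v\equiv 3\bmod 4$, and $bc$ is a square. Let $\mathcal{V}$ be the set of all $v\leq x$ for which there is a design on $v$ points whose triple is regular and not special.

\begin{prop}\label{key}
Uniformly for $0<t\leq 1$, we have
$$\sum_{v\in\mathcal{V}}t^{\nu(v)}\ll xL^{t-21/20}.$$
\end{prop}

\begin{proof}
First, we bound the contribution of all $v\in[2,x]$ with $\nu(v-1)>\frac32\log L$, without using the design. Put $j=\lfloor\frac14\log L\rfloor$. For such $v$, the number $v-1$ has
$$\binom{\nu(v-1)}{j}\geq\frac{(\frac54\log L)^j}{j!}$$
divisors $q$ that are products of $j$ distinct primes from $\cP$. Each such $q$ is at most $z^j\leq\sqrt x$. Apply Lemma~\ref{brun} to the progression $v\equiv 1\bmod q$, where for $\ell\nmid q$ the function $W_\ell$ equals $t$ if $\ell\mid v$ and $1$ otherwise. We obtain that the sum of $t^{\nu(v)}$ over this progression is $\lessapprox xL^{t-1}/q$. The sum of $1/q$ over all possible $q$ is at most $\Lambda^j/j!\leq(\log L)^j/j!$. So the contribution in question is
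$$\lessapprox xL^{t-1}(4/5)^j\ll xL^{t-1.055}.$$

The contribution of the other $v\in\mathcal{V}$ is at most
$$(4/3)^{\frac32\log L}\,\Sigma\leq L^{0.44}\,\Sigma,\qquad\text{where }\Sigma=\sum t^{\nu(v)}(3/4)^{\nu(v-1)}$$
and the sum is over the regular nonspecial triples of designs. Hence it suffices to prove that $\Sigma\lessapprox xL^{t-3/2}$.

Fix $\varepsilon\in\{1,-1\}$ and $m$, and let $Q=1$. Put $W_\ell=0$ if $\ell\mid n$ and $\leg{\varepsilon v}{\ell}\neq 1$. Otherwise, put $W_\ell=t$ if $\ell\mid v$, put $W_\ell=3/4$ if $\ell\mid f$, and put $W_\ell=1$ in the remaining cases. Since $m$ is coprime to $fv$, Eq.~\eqref{residue} shows that a triple with this $\varepsilon$ contributes exactly $(3/4)^{\nu(m)}W$ to $\Sigma$. By Eq.~\eqref{three},
\begin{equation}\label{mean1}
1-\mu_\ell(b)=\frac1\ell\left(\frac74-t-\frac12\leg{-\varepsilon bc}{\ell}\right)\quad\text{if }\ell\nmid bc.
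\end{equation}
If $\ell\mid b$, then $\ell\mid n$ for every $f$, while $v$ runs over $\mathbb{F}_\ell$ together with $f$. So $\mu_\ell(0)\leq 1/2$.

Consider the small triples. As they are regular and not special, $bc$ is good and $-\varepsilon bc$ is not a square. Therefore $S(-\varepsilon bc)\leq C_0$ and
$$\prod_\ell\mu_\ell(b)\lessapprox 2^{-\nu(b)}L^{t-7/4}.$$
By Proposition~\ref{sieve}(1) and Eq.~\eqref{mean}, the small triples contribute
$$\lessapprox xL^{t-7/4}\sum_{2\leq m\leq x}\frac{(3/4)^{\nu(m)}}{m^2}\sum_{b<m}2^{-\nu(b)}+xL^{-9}\lessapprox xL^{t-7/4}\sum_{2\leq m\leq x}\frac{(3/4)^{\nu(m)}}{m\sqrt{\log m}}.$$
By Eq.~\eqref{mean} again, the range $2^i\leq m<2^{i+1}$ contributes $\lessapprox i^{-3/4}$ to the last sum. So this sum is $\lessapprox L^{1/4}$, as required.

Now consider the large triples. We have $\sum_{b\in\mathbb{F}_\ell}\leg{b(m-b)}{\ell}=\pm1$ because $\ell\nmid m$. Averaging Eq.~\eqref{mean1} over $b\neq 0,m$ and adding the term $b=0$, we obtain
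$$1-\mu_\ell\geq\frac{9/4-t}{\ell}-O(\ell^{-2}).$$
So $\prod_\ell\mu_\ell\lessapprox L^{t-9/4}$. By Proposition~\ref{sieve}(2) and Eq.~\eqref{euler}, the large triples contribute
$$\lessapprox xL^{t-9/4}\sum_{m\leq x}\frac{(3/4)^{\nu(m)}}m\lessapprox xL^{t-3/2}.\qedhere$$
\end{proof}

Take $t=1$ in Proposition~\ref{key}. Together with Lemma~\ref{regular}, this shows that for all but $O(xL^{-1/20})$ integers $v\leq x$, the triple of every design on $v$ points is special. For such a design, $v\equiv 3\bmod 4$ and, up to complementation, $(k-1)(v-k)=bcf^2$ is a square by Lemma~\ref{param}. This proves Theorem~\ref{main2}.

\section{Proof of Theorem~\ref{main1}}

A triple is called \emph{realizable} if it is regular and is the triple of the design of a difference set in some group. By Lemma~\ref{regular}, it suffices to count the values of $v$ coming from realizable triples. For such a triple, $v$ is odd and no prime from $\cP$ divides both $n$ and $v$. So Lemma~\ref{mann} has the following consequences.

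\begin{enumerate}
\tm{A} If $\ell\in\cP$ divides $n$, then $\leg{\ell}{p}=1$ for every prime divisor $p$ of $v$.

\tm{B} If $\ell\in\cP$ divides $v$, then every prime dividing $n$ to an odd power has odd order modulo $\ell$ and is a square modulo $\ell$. In particular, $\leg{b/g}{\ell}=1$.
\end{enumerate}
The last equality holds because $n=g^2(a/g)(b/g)$, where $a/g$ and $b/g$ are coprime. Note also that for a good odd squarefree $d>1$, quadratic reciprocity gives
\begin{equation}\label{recip}
\sum_{\ell\in\cP}\frac1\ell\leg{\ell}{d}=S\left((-1)^{(d-1)/2}d\right)\leq C_0.
\end{equation}

We divide the realizable triples into three classes, which are treated in the next three lemmas.

\begin{lemm}\label{few}
The number of $v\leq x$ that come from a realizable triple, satisfy $\nu(v)\leq 2$, and are not primes congruent to $3$ modulo $4$ is $\lessapprox xL^{-21/20}$.
\end{lemm}

\begin{proof}
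Put $t=1/\log L$. Then $L^t\ll 1$, and $t^{\nu(v)}\geq(\log L)^{-2}$ for the $v$ under consideration. So Proposition~\ref{key} gives the required bound for $v\in\mathcal{V}$.

It remains to count the special triples with composite $v$. Here $v$ has a good odd prime divisor $p\leq\sqrt x$. Fix $m$, $b$, and $p$, and let $Q_1=p$ and $Q_2=1$. Put $W_\ell=0$ if $\ell\mid a$ and $\leg{\ell}{p}=-1$. Otherwise, put $W_\ell=t$ if $\ell\mid v$ and $W_\ell=1$ if $\ell\nmid v$. By~(A), our triples have $W\geq t^2$. By Eq.~\eqref{three},
$$1-\mu_\ell(b)=\frac1\ell\left(\frac32-t-\frac12\leg{\ell}{p}\right)\quad\text{if }\ell\nmid bc.$$
So Eq.~\eqref{recip} and Proposition~\ref{sieve}(1) bound the number of our triples with the given $m$, $b$, and $p$ by $\lessapprox xL^{-3/2}/(m^2p)$. The sum of $1/p$ is $O(\log L)$. Since $b$ and $c$ are coprime and $bc$ is a square, we have $b=\beta^2$ and $m=\beta^2+\gamma^2$ for positive integers $\beta$ and $\gamma$. The series $\sum(\beta^2+\gamma^2)^{-2}$ converges, and so the total is $\lessapprox xL^{-3/2}$.
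\end{proof}

A triple is called \emph{degenerate} if it is small, $b/g$ is a square, and $\nu(n)=0$. When $b=g\beta^2$, we use the estimate
\begin{equation}\label{gbeta}
\sum_{g,\beta:\ g\beta^2<m}\frac1g\leq\sum_{g\geq 1}\frac{\sqrt m}{g^{3/2}}\ll\sqrt m.
\end{equation}

\begin{lemm}\label{many}
The number of nondegenerate realizable triples with $\nu(v)\geq 3$ is $\lessapprox xL^{-5/4}$.
\end{lemm}

\begin{proof}
For such a triple, $v$ is divisible by a product $P$ of three distinct primes from $\cP$, and all divisors of $P$ are good. Fix $P$ and $g\leq w$. They are coprime, and so $gP$ divides $v$. For $\ell\in\cP$, put $\theta(\ell)=0$ if $\leg{\ell}{p}=-1$ for some $p\mid P$, and $\theta(\ell)=1$ otherwise. If $\ell\nmid P$, then $\theta(\ell)=\frac18\sum_{d\mid P}\leg{\ell}{d}$. So Eq.~\eqref{recip} yields
\begin{equation}\label{theta}
\sum_{\ell\in\cP}\frac{\theta(\ell)}\ell\leq\frac\Lambda8+O(1).
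\end{equation}

In each of the three cases below, we choose $\xi$ to be either $b/g$ or a prime from $\cP$ dividing $n$. Put $W_\ell=0$ if $\ell\mid n$ and $\theta(\ell)=0$, or if $\ell\mid v$ and $\leg{\xi}{\ell}=-1$. Otherwise, put $W_\ell=1$. By~(A) and~(B), our triples have $W=1$. We have $\mu_\ell(0)\leq\theta(\ell)$ and, by Eq.~\eqref{three},
\begin{equation}\label{mean2}
1-\mu_\ell(b)=\frac1\ell\left(\frac32-\theta(\ell)-\frac12\leg{\xi}{\ell}\right)\quad\text{if }\ell\nmid bc.
\end{equation}
If $\xi$ is a fixed good nonsquare, then Eqs.~\eqref{theta} and~\eqref{mean2} imply that
\begin{equation}\label{eleven}
\prod_\ell\mu_\ell(b)\lessapprox L^{-11/8}.
\end{equation}
The sum of $1/P$ over all $P$ is at most $\Lambda^3\lessapprox 1$. So it suffices to show that in each case the number of triples with given $P$ is $\lessapprox xL^{-5/4}/P$.

\medskip

\emph{Case 1: the triple is large.} Take $\xi=b/g$, regarded as a function on $\mathbb{F}_\ell^2$, and let $Q=gP$ and $h=g$. Averaging Eq.~\eqref{mean2} over $b\neq 0,m$ and adding the term $b=0$, we obtain
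$$1-\mu_\ell\geq\frac{5/2-2\theta(\ell)}\ell-O(\ell^{-2}).$$
So $\prod_\ell\mu_\ell\lessapprox L^{-9/4}$ by Eq.~\eqref{theta}. Proposition~\ref{sieve}(2) gives $\lessapprox xL^{-9/4}/(mg^2P)$ triples for each $m$ and $g$. It remains to sum over $m\leq\sqrt x$ and $g$.

\medskip

\emph{Case 2: the triple is small and $b/g$ is not a square.} Fix $m$ and $b$, and take $\xi=b/g$, which is good as a divisor of $n$. Let $Q_1=gP$ and $Q_2=1$. By Eq.~\eqref{eleven} and Proposition~\ref{sieve}(1), there are $\lessapprox xL^{-11/8}/(m^2gP)$ triples. By~(A), only those $b=g\xi$ with $\theta(\xi)=1$ occur, where $\theta$ is extended to integers as in Section~3. The sum of $1/m^2$ over $m>b$ is at most $1/(g\xi)$. So, by Eqs.~\eqref{euler} and~\eqref{theta}, the total is
$$\lessapprox\frac{xL^{-11/8}}P\sum_g\frac1{g^2}\sum_{\xi\leq x}\frac{\theta(\xi)}\xi\lessapprox\frac{xL^{-5/4}}P.$$

\medskip

\emph{Case 3: the triple is small and $b=g\beta^2$.} Since the triple is nondegenerate, $n$ has a prime divisor $r\in\cP$. This prime is good and does not divide $gP$. It does not divide $b$, because $r\nmid g$ and $r^2\nmid n$. Hence $r\mid a$. Fix $m$, $\beta$, and $r$, and take $\xi=r$, $Q_1=gP$, and $Q_2=r$. By Eq.~\eqref{eleven} and Proposition~\ref{sieve}(1), there are $\lessapprox xL^{-11/8}/(m^2gPr)$ triples. Summing over $r$, then over $g$ and $\beta$ by Eq.~\eqref{gbeta}, and finally over $m$, we obtain $\lessapprox xL^{-11/8}/P$.
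\end{proof}

The remaining class includes the Hadamard parameters with $n$ prime. Here quadratic characters give no saving beyond $1/L$, and we need the oddness of the order in~(B).

\begin{lemm}\label{degenerate}
The number of degenerate realizable triples is $\lessapprox xL^{-1}T^{-1/3}$.
\end{lemm}

\begin{proof}
Write $b=g\beta^2$ and $a=gs^2n_0$, where $n_0$ is squarefree. Then $n=(g\beta s)^2n_0$, and so $gs\leq w$. Put
$$\rho=\frac{\beta}{sm}\in(0,1).$$
Let $\ell\in\cP$ divide $v$. Then $\ell\nmid nm$, and the congruence $am^2\equiv b\bmod\ell$ from Eq.~\eqref{ident} becomes
$$n_0\equiv\rho^2\bmod\ell.$$
By~(B), $n_0$ is a product of elements of odd order modulo $\ell$. Therefore $\rho^2$ has odd order modulo $\ell$.

Fix $m$, $g$, $\beta$, and $s$, and let $Q_1=1$ and $Q_2=gs^2\leq w^2$. Put $\mathcal{E}=\mathcal{E}(\rho)$ if $sm\leq T$, and $\mathcal{E}=\varnothing$ otherwise. Put $W_\ell=0$ if $\ell\mid a$, or if $\ell\mid v$ and $\ell\in\mathcal{E}$. Otherwise, put $W_\ell=1$. By the previous paragraph and the equality $\nu(n)=0$, our triples have $W=1$. By Eq.~\eqref{three},
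$$\prod_\ell\mu_\ell(b)\ll\exp\Big(-\Lambda-\sum_{\ell\in\mathcal{E}}\frac1\ell\Big)\lessapprox\frac1L\Big(\frac{sm}T\Big)^{1/3}.$$
Here the last estimate follows from Lemma~\ref{even} if $sm\leq T$, since $T^{1/3}=\exp(\frac16\sqrt{\log L})$, and it is trivial if $sm>T$. Now Proposition~\ref{sieve}(1) and Eq.~\eqref{gbeta} bound the total number of triples by
$$\lessapprox\frac x{LT^{1/3}}\sum_{m,s}\ \sum_{g\beta^2<m}\frac1{g(sm)^{5/3}}\ll\frac x{LT^{1/3}}\sum_{m,s}\frac1{m^{7/6}s^{5/3}}\ll\frac x{LT^{1/3}}.\qedhere$$
\end{proof}

By Lemmas~\ref{regular},~\ref{few},~\ref{many}, and~\ref{degenerate}, the number of $v\leq x$ in $\mathcal{D}$ that are not primes congruent to $3$ modulo $4$ is
$$\lessapprox\frac xL\exp\left(-\tfrac16\sqrt{\log L}\right).$$
Replacing $\frac16$ by $\frac17$ absorbs the power of $\log L$, and the first assertion of Theorem~\ref{main1} follows. The second assertion and Corollary~\ref{golomb} follow from the first one, Paley's construction, and the prime number theorem for the progression $3\bmod 4$.

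\section{Further discussion}

\subsection{The error term}

In the proof of Theorem~\ref{main1}, all cases except for Lemma~\ref{degenerate} save a fixed power of $\log x$ over the main term. The weak point is illustrated by the Hadamard parameters with $n=s^2r$, where $r$ is a large prime and $2s=2^{2^j}$. Here $\rho=1/(2s)$, and the proportion of primes modulo which $\rho^2$ has even order tends to zero as $j$ grows. So Lemma~\ref{mann} says less and less about the prime divisors of $v=4s^2r-1$. We do not know whether the error term in Theorem~\ref{main1} can be replaced by $O(x/(\log x)^{1+\delta})$ for some $\delta>0$.

\subsection{Special parameters}

The parameters left by Theorem~\ref{main2} cannot be excluded by the Bruck--Ryser--Chowla theorem. Indeed, let $v\equiv 3\bmod 4$, $b=\beta^2$, and $c=\gamma^2$. Then $n=a\beta^2$ and $\lambda=a\gamma^2$, so the equation $x_1^2=nx_2^2-\lambda x_3^2$ has the solution $(0,\gamma,\beta)$. The case $\beta=\gamma=1$ gives the Hadamard parameters. The next case gives, up to complementation, the parameters $(25s-4,5s,s)$ with $s\equiv 3\bmod 4$. Theorem~\ref{main1} says nothing about the difference sets in a group of prime order $p\equiv 3\bmod 4$. It is natural to ask whether, for almost all such $p$, all of them have the Hadamard parameters up to complementation.

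\end{document}
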